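\documentclass[11pt,a4paper]{article}
\usepackage[body={155mm,230mm},top=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\1}{{\bm 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\widetilde\gamma}

\title{Absolute Continuity of Exit Laws from Time Varying Domains with No Regularity in Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Brownian motion in $\bR^d$ stopped when it leaves a domain $\{x_d>b(t,x')\}$, where $b$ is Lipschitz in space and only upper semicontinuous in time. We determine the Lebesgue decomposition of the joint law of the exit time and position. This law is equivalent to surface measure on the set of points where the domain contains a parabolic cone and a Marcinkiewicz integral in the time variable converges. It is singular on the complement of that set. For $d=1$ this gives a necessary and sufficient condition for the first passage time through an arbitrary moving boundary to have a density. We express the density in terms of the Green's function, and we extend the criterion to domains that are locally of this form and to processes with a drift and jumps. The proof of necessity rests on a blow-up analysis of an obstacle problem whose right side is the exit law itself.
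\end{abstract}

\section{Introduction and Definitions}

A time varying domain is an open subset of space-time, and the exit time $\tau$ of a process $X$ is the first instant at which $(t,X_t)$ lies outside it. One of the first questions about $\tau$ is whether it has a density. In the work of Ahmadi, Popier and Sezer \cite{APS} this question comes from backward stochastic differential equations (BSDE) with singular terminal conditions. They show, for a range of superlinear drivers, that the minimal supersolution with terminal condition $\infty\cdot\1_{\{\tau\le T\}}$ attains its terminal value if $\tau$ has a bounded density near $T$. They then derive a continuous density for exit times of diffusions from domains that are smooth in space and time, and they propose more general exit times as a further problem.

Some regularity in time is needed, even for a one dimensional Brownian motion and a single boundary curve. A $C^1$ curve gives a continuous density, see \cite{Pe}. Kaufman and Wu \cite{KW} found $\frac12$-H\"older curves for which the law of $\tau$ is singular. Lewis and Silver \cite{LS} showed that a modulus of continuity $m$ with $\int_0m(h)^2h^{-2}dh<\infty$ suffices, and that no weaker condition on the modulus does. In all dimensions, Lewis and Murray \cite{LM} proved that the exit law is an $A_\infty$ weight if the boundary is a parabolic Lipschitz graph with half a time derivative in BMO. Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN} proved the converse, which is the closest earlier result to ours: if the exit law from a parabolic Lipschitz graph domain is an $A_\infty$ weight, then the half derivative is in BMO. They have since extended this to Ahlfors regular boundaries \cite{BHMN2}.

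These theorems concern estimates that hold uniformly at all points and scales, and they assume quantitative control of the boundary from the start. They do not decide whether the exit law from a given domain has a density, or where. For harmonic measure such questions are the subject of McMillan's theorem in the plane \cite{Mc} and of \cite{AHM} in higher dimensions. We know of no parabolic counterpart, even for $d=1$. The present work provides one, with the following features:
\begin{enumerate}
\item no regularity in time is assumed, not even continuity;
\item the absolutely continuous and singular parts of the exit law are located exactly, by a pointwise condition on the boundary;
\item the density is given by a formula in terms of the Green's function;
\item the criterion for a density persists under localization, drifts and finitely many jumps.
\end{enumerate}

Write $x=(x',x_d)\in\bR^{d-1}\times\bR$ and $\zeta=(t,x')$; for $d=1$ the variable $x'$ is absent. Our only assumption on the boundary is:
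\begin{itemize}
\item[\bf (B)] $b:\bR\times\bR^{d-1}\to\bR$ is bounded and upper semicontinuous, and $|b(t,x')-b(t,y')|\le L|x'-y'|$ for all $t,x',y'$.
\end{itemize}
Upper semicontinuity says precisely that $D\doteq\{(t,x):x_d>b(t,x')\}$ is open. Let $W$ be a $d$ dimensional Brownian motion, $(0,x_*)\in D$, $X=x_*+W$ and
\[
\tau\doteq\inf\{t\ge0:(t,X_t)\notin D\}.
\]
The \emph{exit law} $\omega$ is the law of $(\tau,X'_\tau)$; for $d=1$ it is the law of $\tau$. We compare $\omega$ with Lebesgue measure $d\zeta$, which by (B) is comparable to $dt$ times the surface measure of the time slices. Let $f$ be the density of the absolutely continuous part of $\omega$. The \emph{Green's function} $u(t,\cdot)$ is the density of $\bP(\tau>t,X_t\in dx)$.

For an integer $M\ge1$ define
\[
b^M(t,x')\doteq\sup_{s}\big\{b(s,x')-M|s-t|^{1/2}\big\},\qquad
S^M(t,x')\doteq\int_\bR\frac{|b^M(s,x')-b^M(t,x')|^2}{|s-t|^2}\,ds .
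\]
The function $b^M$ is the least majorant of $b$ that is $\frac12$-H\"older in $t$ with constant $M$. It is bounded and $L$-Lipschitz in $x'$.

\begin{definition}
A point $\zeta$ is \emph{good} if $b^M(\zeta)=b(\zeta)$ and $S^M(\zeta)<\infty$ for all sufficiently large $M$. The Borel set of good points is denoted by $E$.
\end{definition}

The first condition says that $D$ contains a parabolic cone with vertex $(\zeta,b(\zeta))$. Passing to $b^M$ in the second condition fills in the narrow dips of $b$, which the process rarely enters. If $b$ is $\frac12$-H\"older in $t$, then $b^M=b$ for large $M$, and $(t,x')$ is good if and only if the Marcinkiewicz integral
\[
\int_\bR\frac{|b(s,x')-b(t,x')|^2}{|s-t|^2}\,ds
\]
converges. Our main result, Theorem \ref{t:main}, states that
\[
\omega\sim d\zeta\ \text{ on }E\cap\{t>0\},\qquad \omega\perp d\zeta\ \text{ on }E^c .
\]
In particular, for $d=1$, \emph{the first passage time has a density if and only if it is almost surely a good time, and its law is singular if and only if almost no positive time is good.}

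Section \ref{s:good} treats the good points. We cover them by contact sets of $b$ with majorants to which the Lewis--Murray theorem applies, and transfer null sets from the smaller domain to $D$ by a zero-one law. Transfer arguments of this type are known for harmonic measure, see \cite{AAM}.

Section \ref{s:blowup} contains the main step: at almost every point where $f>0$ the domain contains a parabolic cone, in which $u$ grows linearly. The idea is as follows. The vertical primitive of $u$ solves an obstacle problem with right side $\omega$. At a Lebesgue point of $\omega$ the right side is asymptotically constant, however rough $b$ may be, so the blow-up limits solve the classical parabolic obstacle problem. They fall into three types, and two of the types can occur only on null sets. The vertical primitive is Baiocchi's transform \cite{Ba}. For $d=1$ the link with an obstacle problem is familiar from the inverse first passage problem, see \cite{EJ}.

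In Section \ref{s:square} we deduce the convergence of $S^M$, using an integration by parts taken from \cite{BHMN}, and we prove the main theorem. Section \ref{s:times} gives the consequences for exit times, and Section \ref{s:conclusion} lists what remains open.

\subsection{Notation and results from prior works}

We use the parabolic metric defined by $\|(t,x)\|=(|t|+|x|^2)^{1/2}$, both on $\bR^{1+d}$ and on the space of the $\zeta$ variable. In the latter, the ball $B_r(\zeta)$ has measure $|B_1|r^{d+1}$. The heat kernel is $p_t$, and $\cH\doteq\partial_t-\frac12\Delta$. The function $u$ is smooth and solves $\cH u=0$ in $D\cap\{t>0\}$. We set $u=0$ outside $D$. Then
\begin{equation}\label{e:sub}
u(t,x)\le p_t(x-x_*),\qquad u(t,\cdot)\le p_{t-s}*u(s,\cdot),\quad 0<s<t .
\end{equation}
For $z=(s,y)\in D$ we write $\omega^z$ for the exit law of a Brownian motion started from $y$ at time $s$. For a Borel set $Z$, the function $z\mapsto\omega^z(Z)$ solves the backward heat equation in $D$, so it is continuous. Sets defined below by a condition on a continuum of parameters are complements of projections of Borel sets, hence Lebesgue measurable. The constant $C$ may change from line to line.

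We use two results from the literature.

\medskip\noindent{\bf (R1)} (Lewis and Murray \cite{LM}, see also \cite{HL}; the hypothesis is written in the form given by Strichartz \cite{St}.) \emph{Let $\gamma(\zeta)$ be Lipschitz for the parabolic metric, and suppose that for all $x'$ and all bounded intervals $I$}
\begin{equation}\label{e:LM}
\int_I\int_I\frac{|\gamma(s,x')-\gamma(t,x')|^2}{|s-t|^2}\,dt\,ds\le C|I| .
\end{equation}
\emph{Then the exit law from $\{x_d>\gamma(\zeta)\}$, for any starting point $(s,y)$ in this domain, is equivalent to Lebesgue measure on $\{t>s\}$.}

\medskip
For $c>0$ let $\cG_c$ be the set of continuous functions $V\ge0$ on $\bR^{1+d}$ such that
\[
\cH V=-c\,\1_{\{V>0\}},\qquad \sup_{z\neq0} V(z)/\|z\|^2<\infty .
\]
Put $V_\lambda(s,y)\doteq\lambda^{-2}V(\lambda^2s,\lambda y)$ and
\[
J(V)\doteq\int\Big(\tfrac14|\nabla V|^2-\tfrac12V^2+cV\Big)(-1,y)\,p_1(y)\,dy .
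\]

\noindent{\bf (R2)} (Weiss's monotonicity formula \cite{We}, and the classification of homogeneous solutions, see Caffarelli, Petrosyan and Shahgholian \cite{CPS}.) \emph{For $V\in\cG_c$,}
\[
\lambda\,\partial_\lambda J(V_\lambda)=\tfrac12\int(\lambda\,\partial_\lambda V_\lambda)^2(-1,y)\,p_1(y)\,dy\ge0 .
\]
\emph{If $J(V_\lambda)$ is constant for $0<\lambda\le\lambda_0$, then on $\{-\lambda_0^2\le s\le0\}$ the function $V$ is homogeneous of degree two and is one of}
\[
0,\qquad c\,(y\cdot e)_+^2\ \ (|e|=1),\qquad -ms+P(y),
\]
\emph{where $P$ is a quadratic form and $m+\frac12\Delta P=c$. The corresponding values of $J$ are $0$, $c^2/4$ and $c^2/2$.}

\medskip
Note also that two elements of $\cG_c$ which agree at $s=0$ agree for $s>0$. Indeed, the positive part of their difference is subcaloric and has polynomial growth.

\section{The exit law on the good points}\label{s:good}

This section shows that $\omega$ and Lebesgue measure have the same null sets in $E\cap\{t>0\}$. Call a nonempty compact set $F\subset\{t>0\}$ \emph{uniform} if there are $M$, $A$ and $h_0>0$ such that, with $\gamma\doteq b^{2M}$, every $\zeta=(t,x')\in F$ satisfies
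\begin{equation}\label{e:unif}
b^M(\zeta)=b(\zeta),\quad S^{2M}(\zeta)\le A,\quad
|\gamma(s,x')-\gamma(t,x')|\le\tfrac M{10}|s-t|^{1/2}\ \text{ for }|s-t|\le h_0 .
\end{equation}
Each good point satisfies \eqref{e:unif} for some integers $M$, $A$, $1/h_0$. To see this, suppose that $|\gamma(s,x')-\gamma(t,x')|>\frac M{10}|s-t|^{1/2}$. By H\"older continuity, an interval around $s$ of length proportional to $|s-t|$ then contributes a fixed positive amount to $S^{2M}(\zeta)$. This cannot happen for $s$ arbitrarily close to $t$. By inner regularity, a Borel subset of $E\cap\{t>0\}$ that has positive measure, for $\omega$ or for $d\zeta$, therefore contains a uniform set of positive measure.

Fix a uniform set $F$ and let $\rho(\zeta)$ be the parabolic distance to $F$. The function $\gamma$ is Lipschitz with constant $M_1\doteq2M+L$, and it equals $b$ on $F$. Define
\[
\tg(\zeta)\doteq\min_{w\in F}\big\{\gamma(w)+M_1\|\zeta-w\|\big\}.
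\]
This function is $M_1$-Lipschitz and $b\le\gamma\le\tg\le\gamma+2M_1\rho$. In particular $\tg=b$ on $F$.

\begin{lemma}\label{l:major}
The function $\tg$ satisfies \eqref{e:LM}.
\end{lemma}
\begin{proof}
Fix $x'$ and drop it from the notation. By symmetry it suffices to bound, uniformly in $s$, the integral over those $t$ for which $\rho(t)\le\rho(s)$.

For $w\in F$, the squared distances from $w$ to $(s,x')$ and to $(t,x')$ differ by at most $|s-t|$. Hence $|\tg(s)-\tg(t)|\le M_1|s-t|/\rho(s)$ if $\rho(s)>0$. The range $|s-t|\le2\rho(s)^2$ thus contributes at most $4M_1^2$.

Now let $|s-t|>2\rho(s)^2$, and let $(s^*,y')\in F$ be nearest to $(s,x')$. Then $|t-s^*|\le\frac32|t-s|$ and
\[
|\tg(s)-\tg(t)|\le|\gamma(s^*,y')-\gamma(t,y')|+4M_1\rho(s).
\]
This range contributes at most $\frac92S^{2M}(s^*,y')+32M_1^2\le\frac92A+32M_1^2$.
\end{proof}

We next show that a process which has dropped below $\tg$ has a definite chance of leaving $D$ away from $F$.

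\begin{lemma}\label{l:kill}
There are $c_0,\rho_0>0$ such that $\omega^z(F)\le1-c_0$ whenever $z=(s_0,y)\in D$, $y_d\le\tg(s_0,y')$ and $\rho(s_0,y')\le\rho_0$.
\end{lemma}
\begin{proof}
Take $\rho_0^2=h_0/15$ and write $\rho=\rho(s_0,y')$. Since $\tg=b$ on $F$ and $z\in D$, we have $\rho>0$. Let $w=(t,x')\in F$ be nearest to $(s_0,y')$ and put $s=s_0+\rho^2/2$. Then $|s-t|\le\frac32\rho^2\le h_0/10$.

Work at this fixed $x'$. The supremum defining $\gamma(s)$ is attained, say $\gamma(s)=b(r)-2M|r-s|^{1/2}$. We have $\gamma(s)\ge b(t)-2M|s-t|^{1/2}$. Since $b^M(w)=b(w)$, we also have
\[
b(r)\le b(t)+M|r-s|^{1/2}+M|s-t|^{1/2}.
\]
Together these give $|r-s|\le9|s-t|$, so that $|r-t|\le10|s-t|\le h_0$. Now \eqref{e:unif} yields
\[
2M|r-s|^{1/2}\le\gamma(r)-\gamma(s)\le\tfrac M{10}(\sqrt{10}+1)|s-t|^{1/2}\le\tfrac M2|s-t|^{1/2}.
\]
Thus $|r-s|\le|s-t|/16$, and $\rho^2/4\le r-s_0\le3\rho^2/4$.

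Moreover $b(r,x')\ge\gamma(s,x')\ge b(w)-C\rho$, while $y_d\le b(w)+M_1\rho$. By (B), there is a constant $C_1$ such that $b(r,\cdot)\ge y_d-C_1\rho$ within distance $\rho/4$ of $y'$. Consider the event that the process started at $z$ satisfies $|X'-y'|<\rho/4$ on $[s_0,r]$ and $X^d_r<y_d-C_1\rho$. By scaling, its probability is at least some $c_0>0$. On this event $\tau\le r$ and $\|(\tau,X'_\tau)-(s_0,y')\|<\rho$, so $(\tau,X'_\tau)\notin F$.
\end{proof}

\begin{proposition}\label{p:good}
On $E\cap\{t>0\}$, $\omega$ is equivalent to Lebesgue measure.
\end{proposition}
\begin{proof}
It suffices to show that a uniform set $F$ has $\omega(F)>0$ if and only if $|F|>0$. Let $\widetilde D=\{x_d>\tg\}\subset D$. By Lemma \ref{l:major}, (R1) applies to $\widetilde D$.

Suppose $|F|>0$ and take $s>0$ smaller than all the times in $F$. With positive probability $\tau>s$ and $(s,X_s)\in\widetilde D$. By (R1), with positive probability the process then leaves $\widetilde D$ above $F$. There $\tg=b$, so it leaves $D$ at the same moment. Hence $\omega(F)>0$.

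Suppose $|F|=0$ and let $\Gamma=\{(\tau,X'_\tau)\in F\}$. The martingale $\bP(\Gamma\,|\,\mathcal F^W_s)$ is continuous and equals $\omega^{(s,X_s)}(F)$ for $s<\tau$. On $\Gamma$ it tends to $1$ as $s\uparrow\tau$, and $\rho(s,X'_s)\to0$. By Lemma \ref{l:kill}, almost surely on $\Gamma$ there is a rational $s<\tau$ such that the process stays in $\widetilde D$ during $[s,\tau)$. Then $\tau$ is the first exit time from $\widetilde D$ after $s$, and this exit takes place above $F$. For each rational $s$ this has probability zero by (R1). Hence $\omega(F)=0$.
\end{proof}

\section{Points of positive density}\label{s:blowup}

We now start from the information $f>0$ and recover the geometry of $D$. Define
\[
U(t,x)\doteq\int_{-\infty}^{x_d}u(t,x',a)\,da,\qquad t>0 .
\]
This function vanishes outside $D$. Let $\phi\in C_c^\infty(\{t>0\})$. It\^o's formula, applied to $\int_{x_d}^\infty\phi(t,x',a)\,da$, gives
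\[
\iint U\,(\partial_t+\tfrac12\Delta)\phi=\bE\int_{X^d_\tau}^\infty\phi(\tau,X'_\tau,a)\,da .
\]
Since $X^d_\tau\le b(\tau,X'_\tau)$, this means that
\begin{equation}\label{e:obst}
\cH U=-\vartheta\cdot(\omega\otimes dx_d),\qquad 0\le\vartheta\le1,\qquad\vartheta=1\text{ on }D,
\end{equation}
for a Borel function $\vartheta$. The map $t\mapsto U(t,\cdot)$ is weakly right continuous, because so is $t\mapsto\bP(\tau>t,X_t\in\cdot)$.

Call $\zeta_0=(t_0,x_0')$ a \emph{point of positive density} if $t_0>0$, $c\doteq f(\zeta_0)\in(0,\infty)$ and
\begin{equation}\label{e:leb}
|\omega-c\,d\zeta|\big(B_r(\zeta_0)\big)=o(r^{d+1}),\qquad r\to0 .
\end{equation}
By the Lebesgue differentiation theorem, almost every point of $\{f>0\}$ is of this kind. Fix such a point and put $z_0=(t_0,x_0)\doteq(\zeta_0,b(\zeta_0))$. We have the a priori estimate
\begin{equation}\label{e:growth}
U(z)\le C\|z-z_0\|^2,\qquad z=(t,x),\ t\ge t_0/2,
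\end{equation}
whose proof is given in the Appendix. With $\Phi_r(s,y)=(t_0+r^2s,x_0+ry)$ define
\[
U_r\doteq r^{-2}\,(U\1_{\{t\ge t_0/2\}})\circ\Phi_r,\qquad u_r\doteq r^{-1}u\circ\Phi_r,\qquad D_r\doteq\Phi_r^{-1}(D).
\]

\begin{lemma}\label{l:compact}
Every sequence of radii tending to $0$ has a subsequence $r_n$ along which $U_{r_n}$ converges in $L^1_{\rm loc}$ to some $V\in\cG_c$. The limit has the following properties:
\begin{enumerate}
\item $V(0,y)=0$ for $y_d\le-L|y'|$;
\item every compact subset of $\{V>0\}$ lies in $D_{r_n}$ for large $n$, and on it $u_{r_n}\to\partial_dV$ together with all derivatives.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a bounded cylinder and let $r$ be small. By \eqref{e:obst} and \eqref{e:leb},
\[
\cH U_r=-c\,\vartheta_r-\eps_r\quad\text{in }Q,
\]
where $\vartheta_r=\vartheta\circ\Phi_r$ and $\eps_r$ is a signed measure with $|\eps_r|(Q)\to0$. Let $P_r$ be the heat potential of $\1_Q\eps_r$. Then $\|P_r(s,\cdot)\|_{L^1}\le|\eps_r|(Q)$ for almost every $s$, and $\cH(U_r+P_r)=-c\,\vartheta_r$ in $Q$. By \eqref{e:growth} and interior estimates, the functions $U_r+P_r$ are bounded in $W^{2,1}_{p,\rm loc}(Q)$ for every $p<\infty$. So a subsequence converges locally uniformly.

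A diagonal argument gives a continuous function $V\in W^{2,1}_{p,\rm loc}(\bR^{1+d})$ with $0\le V\le C\|z\|^2$ and
\begin{equation}\label{e:slice}
\sup_{|s|\le R}\ \int_{|y|<R}|U_{r_n}(s,y)-V(s,y)|\,dy\to0\qquad\text{for every }R .
\end{equation}
Here we have passed from almost every $s$ to every $s$ by weak right continuity. Since $\vartheta_r=1$ wherever $U_r>0$, we get $\cH V=-c$ almost everywhere on $\{V>0\}$. On $\{V=0\}$ the derivatives of $V$ vanish almost everywhere. Thus $V\in\cG_c$.

Suppose that $(s_n,y_n)\notin D_{r_n}$ and $(s_n,y_n)\to(\bar s,\bar y)$. By (B), $U_{r_n}(s_n,\cdot)$ vanishes on the cone $y_n+\{y_d\le-L|y'|\}$. By \eqref{e:slice} and continuity, $V(\bar s,\cdot)$ vanishes on $\bar y+\{y_d\le-L|y'|\}$, and in particular at $\bar y$. Taking $(s_n,y_n)=0$ proves the first property. The same argument along subsequences shows that compact subsets of $\{V>0\}$ eventually lie in $D_{r_n}$. In $\{V>0\}$ the functions $u_{r_n}=\partial_dU_{r_n}$ are then locally caloric and converge as distributions, so they converge smoothly.
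\end{proof}

Let $\cB$ be the set of all limits in Lemma \ref{l:compact}. We have no rate in \eqref{e:leb}, so there is no monotonicity formula for $U$ itself. The next lemma uses (R2) on $\cB$ only. Its argument is the one that shows that a Lyapunov function with few critical values is constant on a limit set, see \cite{Be}.

\begin{lemma}\label{l:types}
One of the following holds:
\begin{itemize}
\item[\rm(I)] $\cB=\{0\}$;
\item[\rm(II)] every $V\in\cB$ equals $-cs$ for $s\le0$;
\item[\rm(III)] every $V\in\cB$ equals $c\,(y\cdot e)_+^2$ on $\bR^{1+d}$, for a unit vector $e$ with $e_d>0$ and $|e'|\le Le_d$.
\end{itemize}
\end{lemma}
\begin{proof}
The set $\cB$ is compact in $L^1_{\rm loc}$ and invariant under $V\mapsto V_\lambda$. Its elements satisfy \eqref{e:growth} with a common constant. By interior estimates, $|\nabla V|\le C\|z\|$ on $\cB$, and $L^1_{\rm loc}$ convergence in $\cB$ implies locally uniform convergence of $V$ and $\nabla V$. So $J$ is continuous on $\cB$. Extend it continuously to $L^1_{\rm loc}$ by Tietze's theorem, and put $g(r)=J(U_r)$. This is a continuous function of $r>0$, bounded near $0$.

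We claim that $g$ has a limit at $0$. If not, choose $\ell\notin\{0,c^2/4,c^2/2\}$ and $\eps>0$ with $\liminf g<\ell<\ell+\eps<\limsup g$. There are radii $r_n'<r_n\to0$ such that
\[
g(r_n')\ge\ell+\eps,\qquad g(r_n)=\ell,\qquad g\ge\ell\text{ on }[r_n',r_n].
\]
We may assume that $U_{r_n}\to V\in\cB$ and $r_n'/r_n\to\lambda_0\in[0,1]$. Then $J(V)=\ell$. If $\lambda_0>0$, we get $J(V_{\lambda_0})\ge\ell+\eps$, which contradicts monotonicity. If $\lambda_0=0$, we get $J(V_\lambda)\ge\ell$ for all $\lambda\le1$. Then $J(V_\lambda)$ is constant on $(0,1]$, and (R2) contradicts the choice of $\ell$. This proves the claim.

Hence $J$ is constant on $\cB$. By scale invariance and (R2), every $V\in\cB$ has one of the three listed forms on $\{s\le0\}$, and the value of $J$ shows that it is the same form for all $V$. Now use that $V(0,\cdot)$ vanishes on $\{y_d\le-L|y'|\}$. In the polynomial case this forces $P=0$ and $m=c$. In the half space case it forces $e_d>0$ and $|e'|\le Le_d$. The values for $s>0$ in (I) and (III) follow from the uniqueness noted after (R2).
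\end{proof}

\begin{lemma}\label{l:null}
The points of positive density of types {\rm(I)} and {\rm(II)} form a Lebesgue null set.
\end{lemma}
\begin{proof}
At a point of type (I), $U_r\to0$ in $L^1_{\rm loc}$, so the nonnegative measures $-\cH U_r$ tend to zero on bounded sets. By \eqref{e:obst}, the mass that $-\cH U$ gives to $B_r(\zeta_0)\times(b(\zeta_0),b(\zeta_0)+r)$ is at least $r\,\omega\{\zeta\in B_r(\zeta_0):b(\zeta)\le b(\zeta_0)\}$. Therefore
\begin{equation}\label{e:low}
\omega\{\zeta\in B_r(\zeta_0):b(\zeta)\le b(\zeta_0)\}=o(r^{d+1}).
\end{equation}
Let $Z$ be a bounded measurable set of points satisfying \eqref{e:low}, on which $f$ is bounded below by a positive constant. Put
\[
\phi_r(\zeta_0)=r^{-d-1}\big|\{\zeta\in Z\cap B_r(\zeta_0):b(\zeta)\le b(\zeta_0)\}\big| .
\]
These functions are bounded and tend to $0$ on $Z$. On the other hand, exchanging the roles of $\zeta$ and $\zeta_0$ and using the density theorem gives
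\[
\int_Z\phi_r\ge\frac1{2r^{d+1}}\big|\{(\zeta,\zeta_0)\in Z\times Z:\|\zeta-\zeta_0\|<r\}\big|\longrightarrow\frac12|B_1|\,|Z| .
\]
Hence $|Z|=0$.

At a point of type (II), every limit is positive at $s=-1$, $y=(0,-1)$. By Lemma \ref{l:compact} this point belongs to $D_r$ for all small $r$. So there is an $n$ such that
\begin{equation}\label{e:fast}
b(t_0,x_0')-b(t_0-h,x_0')\ge\sqrt h,\qquad0<h\le1/n .
\end{equation}
Fix $x_0'$ and $n$. Suppose that the times $t_0$ satisfying \eqref{e:fast} have positive outer measure in some interval of length $1/n$. Then there is $a>0$ such that, for every $k$, this interval contains $k+1$ such times with consecutive gaps at least $a/k$. Along them $b$ increases by at least $\sqrt{ak}$, which is impossible for large $k$. Fubini's theorem completes the proof.
\end{proof}

The lemmas above give the main result of this section.

\begin{proposition}\label{p:cone}
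Let $\Lambda=L+1$. For almost every $\zeta_0$ with $f(\zeta_0)>0$ there is an integer $n$ with the following property. If $h\doteq x_d-b(\zeta_0)$ satisfies $0<h\le1/n$ and $\Lambda\|\zeta-\zeta_0\|\le h$, then $(\zeta,x_d)\in D\cap\{t>0\}$, and at this point
\begin{equation}\label{e:cone}
\frac hn\le u\le nh,\qquad\frac1n\le\partial_du\le|\nabla u|\le n,\qquad|\nabla^2u|\le\frac nh .
\end{equation}
Moreover, for almost every such $\zeta_0$,
\begin{equation}\label{e:formula}
f(\zeta_0)=\lim_{h\downarrow0}\frac{|\nabla u|^2}{2\,\partial_du}\big(\zeta_0,b(\zeta_0)+h\big).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{l:null} we may assume that $\zeta_0$ is of type (III). On the compact set $\Sigma=\{y_d=1,\ \Lambda\|(s,y')\|\le1\}$, each vector $e$ allowed in (III) satisfies
\[
y\cdot e\ge e_d/\Lambda,\qquad e_d\ge(1+L^2)^{-1/2}.
\]
Apply Lemma \ref{l:compact} along arbitrary sequences of radii. It follows that $\Sigma\subset D_h$ for small $h$. It also follows that, on $\Sigma$, the function $u_h$ and its first two space derivatives are within $o(1)$ of those of $2c\,e_d\,(y\cdot e)$, for some allowed $e=e(h)$. This gives \eqref{e:cone}. For each of these linear functions $|\nabla u|^2/(2\partial_du)=c$, which gives \eqref{e:formula}.
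\end{proof}

\section{The square function and the main theorem}\label{s:square}

It remains to prove that $S^M$ is finite at almost every point given by Proposition \ref{p:cone}. Let $F$ be a nonempty compact set on which the cone property \eqref{e:cone} holds with a fixed $n$. For $(t,x')\in F$ we then have $b(s,x')\le b(t,x')+\Lambda|s-t|^{1/2}$ whenever $\Lambda|s-t|^{1/2}\le1/n$. Since $b$ is bounded, there is $M_0=M_0(n)$ such that $b^M=b$ on $F$ for all $M\ge M_0$.

Fix $M\ge M_0$. In this section $\gamma\doteq b^M$, $\rho$ is the distance to $F$, and $\delta\doteq x_d-\gamma(\zeta)$. Put $K=2(M+L+\Lambda)$, $r_0=1/(2n)$ and
\[
\Omega\doteq\{K\rho(\zeta)<\delta<r_0\}.
\]
This set is open and bounded. Let $(\zeta,x_d)\in\Omega$ and let $\zeta_0\in F$ be nearest to $\zeta$. Then $h=x_d-b(\zeta_0)$ lies between $\delta/2$ and $3\delta/2$, and $\Lambda\|\zeta-\zeta_0\|\le h$. So $\Omega\subset D\cap\{t>0\}$, and for some constant $C_0\ge1$
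\begin{equation}\label{e:saw}
\delta/C_0\le u\le C_0\delta,\qquad1/C_0\le\partial_du\le|\nabla u|\le C_0,\qquad|\nabla^2u|+|\partial_tu|\le C_0/\delta\quad\text{in }\Omega .
\end{equation}

The computation in the next lemma follows \cite{BHMN}.

\begin{lemma}\label{l:parts}
There are $K_1>K$ and $0<r_2<r_0$ such that $\iint_{\Omega'}\delta\,|\nabla^2u|^2<\infty$, where $\Omega'\doteq\{\delta>0,\ K_1\rho\le\delta\le r_2\}$.
\end{lemma}
\begin{proof}
Let $\varphi$ be smooth, with $0\le\varphi\le1$, $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. Put $K'=4C_0K$ and $r_1=r_0/(4C_0)$. For $\eps>0$ define
\[
\eta=\varphi(K'^2\rho^2/u^2)\,\varphi(\eps/u)\,\varphi(u/r_1)\quad\text{in }\Omega .
\]
By \eqref{e:saw}, $\eta$ has compact support in $\Omega$. The function $\rho^2$ is locally Lipschitz, with $|\partial_t\rho^2|\le1$ and $|\nabla\rho^2|\le2\rho$. Hence $|\nabla\eta|\le C/\delta$ and $|\partial_t\eta|\le C/\delta^2$.

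These derivatives vanish unless $\delta$ is comparable to one of $\rho$, $\eps$, $r_1$. On each vertical line, $\int d\delta/\delta$ over these three ranges is bounded. By \eqref{e:saw} we therefore have
\[
\iint|\nabla\eta|\big(u|\nabla u||\nabla^2u|+|\nabla u|^3\big)+|\partial_t\eta|\,u|\nabla u|^2\le C,
\]
uniformly in $\eps$. Write $\simeq$ for equality up to terms bounded by a multiple of this integral, and let $I=\iint\eta\,u_t|\nabla u|^2$. Since $|\nabla^2u|^2=(\frac12\Delta-\partial_t)|\nabla u|^2$, integration by parts gives
\[
\iint\eta\,u|\nabla^2u|^2\simeq\iint\eta\,\big(\tfrac12\Delta u+u_t\big)|\nabla u|^2=2I .
\]
Integrating by parts first in $t$ and then in $x$ gives
\[
I\simeq-2\iint\eta\,u\,\nabla u\cdot\nabla u_t\simeq2\iint\eta\,u_t\big(|\nabla u|^2+u\Delta u\big)=2I+4\iint\eta\,u\,u_t^2 .
\]
Hence $\iint\eta\,u\,(|\nabla^2u|^2+8u_t^2)\le C$. Let $\eps\to0$, and take $K_1=C_0K'$ and $r_2=r_1/C_0$.
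\end{proof}

\begin{lemma}\label{l:trace}
$S^M<\infty$ almost everywhere on $F$.
\end{lemma}
\begin{proof}
Let $R=K_1+M$ and $r_3=r_2/(3R)$. Since $\gamma$ is bounded, it suffices to prove that
\begin{equation}\label{e:goal}
\int_F\int_{|s-t|\le r_3^2}\frac{|\gamma(s,x')-\gamma(t,x')|^2}{|s-t|^2}\,ds\,dt\,dx'<\infty .
\end{equation}
Fix $x'$ and drop it from the notation. Put $a_s=K_1\rho(s)$ and $q_s(y)=u(s,\gamma(s)+y)$ for $y>0$, $a_s\le y\le r_2$.

Let $t\in F$ and $r=|s-t|^{1/2}\le r_3$. Then $a_s\le K_1r$ and $a_t=0$. We first compare $q_s$ with a linear function. The derivative of $q_s(y)-yq_s'(y)$ is $-yq_s''(y)$. By \eqref{e:saw}, the absolute value of this expression at $y=a_s$ is at most $Ca_s$; if $a_s=0$, it tends to $0$ as $y\downarrow0$. Put $\alpha_s=q_s'(3Rr)\ge1/C_0$. Using also $y|q_s'(y)-\alpha_s|\le\int_y^{3Rr}v|q_s''(v)|dv$, we find for $a_s\le y\le3Rr$
\begin{equation}\label{e:lin}
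|q_s(y)-\alpha_sy|\le Ca_s+e_s(r),\qquad e_s(r)\doteq\int_{a_s}^{3Rr}v\,|q_s''(v)|\,dv .
\end{equation}
The same holds with $t$ in place of $s$.

Let $Y=[\gamma(t)+Rr,\gamma(t)+2Rr]$, and let $\Pi$ be the product of $Y$ with the time interval between $s$ and $t$. On $\Pi$ we have $K_1r\le\delta\le3Rr$ and $\rho\le r$, so $\Pi\subset\Omega'$. Consider the affine function
\[
\ell(x_d)=\alpha_s\,(x_d-\gamma(s))-\alpha_t\,(x_d-\gamma(t)).
\]
Its absolute value at $\gamma(t)$ is $\alpha_s|\gamma(s)-\gamma(t)|$. Because $\ell$ is affine, this is at most a constant times the average of $|\ell|$ over $Y$. By \eqref{e:lin},
\[
|\gamma(s)-\gamma(t)|\le C\Big(a_s+e_s(r)+e_t(r)+\frac1r\iint_\Pi|\partial_tu|\Big).
\]
Since $\partial_tu=\frac12\Delta u$ and $|\Pi|=Rr^3$, the Cauchy--Schwarz inequality gives
\[
|\gamma(s)-\gamma(t)|^2\le C\Big(a_s^2+e_s(r)^2+e_t(r)^2+\iint_\Pi\delta\,|\nabla^2u|^2\Big).
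\]
We divide by $|s-t|^2=r^4$ and integrate each of the terms.

For the first term, $|s-t|\ge\rho(s)^2$ when $t\in F$. So the integral in $t$ is at most $2K_1^2$, and $(s,x')$ ranges over a bounded set.

For the second term we integrate in $t$ first. Hardy's inequality gives
\[
\int_0^{r_3}e_s(r)^2\,\frac{dr}{r^3}\le C\int_{a_s}^{r_2}v\,q_s''(v)^2\,dv .
\]
The integral of the right side in $(s,x')$ is at most $C\iint_{\Omega'}\delta|\nabla^2u|^2$. The third term is treated in the same way, integrating in $s$ first.

For the last term, a given point of $\Omega'$ can belong to $\Pi$ only if $r$ is comparable to its value of $\delta$ and $t$ lies within $r^2$ of its time coordinate. The measure $ds\,dt/|s-t|^2$ of this set of pairs is bounded by a constant. So this term also contributes at most $C\iint_{\Omega'}\delta|\nabla^2u|^2$. Lemma \ref{l:parts} now gives \eqref{e:goal}.
\end{proof}

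We can now state and prove the main result.

\begin{theorem}\label{t:main}
Let $d\ge1$ and let $b$ satisfy {\rm(B)}. Then:
\begin{enumerate}
\item on $E\cap\{t>0\}$ the exit law $\omega$ is equivalent to Lebesgue measure, and its density is given almost everywhere by \eqref{e:formula};
\item the restriction of $\omega$ to the complement of $E$ is singular.
\end{enumerate}
In particular, $\omega$ is absolutely continuous if and only if $(\tau,X'_\tau)\in E$ almost surely, and $\omega$ is singular if and only if $|E\cap\{t>0\}|=0$.
\end{theorem}
\begin{proof}
Proposition \ref{p:good} gives the equivalence in the first statement. In particular $f>0$ almost everywhere on $E\cap\{t>0\}$, and the formula follows from Proposition \ref{p:cone}.

By Proposition \ref{p:cone}, the set $\{f>0\}$ is covered, up to a null set, by countably many compact sets $F$ of the kind considered in this section. On each of them, for every integer $M\ge M_0$, we have $b^M=b$ everywhere and, by Lemma \ref{l:trace}, $S^M<\infty$ almost everywhere. So almost every point of $\{f>0\}$ is good. That is, $f=0$ almost everywhere on $E^c$, which is the second statement.
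\end{proof}

\begin{remark}
For $d=1$, formula \eqref{e:formula} reads $f(t)=\frac12\partial_xu(t,b(t)+)$. This is the classical formula for smooth boundaries. By the theorem it holds at almost every good time of an arbitrary boundary.
\end{remark}

\section{Densities of exit times}\label{s:times}

Theorem \ref{t:main} is local, and its null sets are unaffected by a change of drift. This allows more general domains and processes. Let $O\subset\bR^{1+d}$ be an open set containing $(0,x_*)$, and let $T<\infty$. Assume that $\partial O\cap\{0<t\le T\}$ is covered by open sets $N_1,N_2,\dots$ such that in $N_j$, after a rotation of the space coordinates, $O$ coincides with $\{x_d>b_j(t,x')\}$ for a function $b_j$ satisfying (B). Attach each boundary point to the first $N_j$ that contains it, and call it good if its projection $(t,x')$ is good for $b_j$.

Let $W$ be a Brownian motion of a filtration $(\mathcal F_t)$ satisfying the usual conditions, and let
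\[
X_t=x_*+W_t+\int_0^t\beta_s\,ds+\sum_k\kappa_k\1_{\{T_k\le t\}} .
\]
Here $\beta$ is bounded and progressively measurable, $T_k\uparrow\infty$ are stopping times with absolutely continuous laws, and $\kappa_k$ is $\mathcal F_{T_k}$-measurable. The jump times of a Poisson process are an example. Let $\sigma$ be the exit time of $(t,X_t)$ from $O$, and let $\Gamma=\{\sigma\le T,\ \sigma\ne T_k\text{ for all }k\}$. On $\Gamma$ the exit point lies on $\partial O$.

\begin{theorem}\label{t:times}
If the exit point is good almost surely on $\Gamma$, then the law of $\sigma$ is absolutely continuous on $(0,T]$. For $d=1$ this condition is also necessary.
\end{theorem}
\begin{proof}
The law of $\sigma$ restricted to $\bigcup_k\{\sigma=T_k\}$ is absolutely continuous, because the laws of the $T_k$ are.

Let $\Gamma_j$ be the part of $\Gamma$ on which the exit point is attached to $N_j$. Let $\mu_j$ be the law of $(\sigma,X'_\sigma)$ on $\Gamma_j$, in the coordinates of $N_j$. Write $E_j$ and $\omega_j^z$ for the good set and the exit laws of $b_j$.

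By Girsanov's theorem we may assume that $\beta=0$ on $[0,T]$. On $\Gamma_j$ there is a rational $s<\sigma$ such that $[s,\sigma]$ contains no $T_k$ and $(t,X_t)\in N_j$ on this interval. Then $\sigma$ is the first time after $s$ at which $X_s+W_t-W_s$ leaves $\{x_d>b_j\}$. It follows that a Borel set which is null for every $\omega_j^z$ is null for $\mu_j$.

By Theorem \ref{t:main}, this applies to the Lebesgue null subsets of $E_j$. So $\mu_j$ is absolutely continuous on $E_j$, and the first statement follows by projecting on the time axis.

By Theorem \ref{t:main} again, there is a Lebesgue null set $Z_j$ such that $\omega_j^z(E_j^c\setminus Z_j)=0$ for a countable dense set of starting points $z$. By continuity in $z$ this holds for all of them. So $\mu_j$ is singular on $E_j^c$. When $d=1$, $\mu_j$ is a part of the law of $\sigma$. That law can then be absolutely continuous only if $\mu_j(E_j^c)=0$ for all $j$.
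\end{proof}

\begin{remark}
For $d=1$ and bounded $O$, the theorem also covers a diffusion coefficient $a(t,x)>0$ of class $C^1$. One applies it after the change of variable $x\mapsto\int_0^xa(t,y)^{-1}dy$, and goodness then refers to the transformed boundaries.
\end{remark}

The criterion can be evaluated for concrete boundaries. Observe first that $(t,x')$ is good if, for some $\alpha\in(\frac12,1]$,
\begin{equation}\label{e:holder}
|b(s,x')-b(t,x')|\le C|s-t|^\alpha\quad\text{for all }s .
\end{equation}
Indeed, for large $M$ we have $\min(Ch^\alpha,2\sup|b|)\le Mh^{1/2}$ for all $h\ge0$. Then $b^M(t,x')=b(t,x')$, and $b^M$ satisfies \eqref{e:holder} as well.

\begin{corollary}
Let $d=1$, and let $\tau$ be the first passage time of Section 1.
\begin{enumerate}
\item If $b$ is upper semicontinuous and of bounded variation, then the absolutely continuous part of the law of $\tau$ has an almost everywhere positive density on $(0,\infty)$.
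\item Let $b(t)=\sum_{n\ge0}a_n2^{-n/2}\cos(2^nt)$ with $(a_n)$ bounded. The law of $\tau$ is equivalent to Lebesgue measure on $(0,\infty)$ if $\sum a_n^2<\infty$, and it is singular otherwise.
\item Let $b$ be a path of a fractional Brownian motion with Hurst index $H$ on $[0,T]$, extended by constants. For almost every path, the law of $\tau$ on $(0,T)$ is equivalent to Lebesgue measure if $H>\frac12$, and it is singular if $H\le\frac12$.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case $b$ is differentiable almost everywhere, so \eqref{e:holder} holds almost everywhere with $\alpha=1$.

In the second case $b$ is $\frac12$-H\"older. For $|h|\le2^{-k}$ we have
\[
2^{k/2}|b(t+h)-b(t)|\le C\sum_n|a_n|2^{-|n-k|/2}.
\]
By Young's inequality, the Marcinkiewicz integral is finite everywhere if $\sum a_n^2<\infty$. Conversely, suppose that it is bounded on a set $F\subset[0,2\pi]$ of positive measure. Removing finitely many terms from $b$ preserves this property. If enough terms are removed, Zygmund's lemma on lacunary series \cite[Chapter V, \S6]{Zy} gives a constant $c>0$ such that, for all $h$,
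\[
\int_F|b(t+h)-b(t)|^2dt\ge c\sum_na_n^2\,2^{-n}\,|e^{i2^nh}-1|^2 .
\]
Integration against $dh/h^2$ yields $\sum a_n^2<\infty$.

In the third case, \eqref{e:holder} holds everywhere if $H>\frac12$. If $H\le\frac12$, the law of the iterated logarithm and Fubini's theorem show that, for almost every path and almost every $t\in(0,T)$,
\[
\limsup_{h\downarrow0}\frac{b(t+h)-b(t)}{\sqrt h}=\infty .
\]
Such times are not good.
\end{proof}

The absolutely continuous halves of the second and third statements are already covered by \cite{LS}. Boundaries of Weierstrass type are studied in \cite{BH}, and a transition at the exponent $\frac12$ for fluctuating boundaries is described in \cite{TM}.

\section{Conclusion}\label{s:conclusion}

We have found the Lebesgue decomposition of the exit law of Brownian motion from domains with Lipschitz time slices and arbitrary dependence on time. In dimension one this settles when a first passage time has a density. In every dimension it gives a sufficient condition that involves only the points at which the process actually exits.

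Several questions are not answered here. For $d\ge2$ our criterion is necessary and sufficient for the joint law of the exit time and position, but we have only shown it to be sufficient for the time alone. We characterize the existence of a density and not its boundedness, which is the hypothesis used for BSDE in \cite{APS}. Variable diffusion matrices in dimension $d\ge2$, jumps of infinite activity and time slices that are not Lipschitz are also left open.

\appendix
\section{Proof of the upper bound (\ref{e:growth})}

By \eqref{e:leb} and the finiteness of $\omega$, there is $A$ such that $\omega(B_r(\zeta_0))\le Ar^{d+1}$ for all $r>0$. Let
\[
m(r)=\sup\{U(z):\|z-z_0\|\le r,\ t\ge t_0/2\}.
\]
By \eqref{e:sub} this is a bounded function of $r$.

Fix $\lambda\ge2$ and $r$ with $r^2\le t_0/4$, and put $s=t_0-2r^2$. Consider the event
\[
\Gamma=\{\tau>s,\ |X'_s-x_0'|<\lambda r,\ X^d_s<b(\zeta_0)+\lambda r\}.
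\]
Given $\Gamma$, there is a probability at least $c_\lambda>0$, independent of $r$, that $|X'-x_0'|<2\lambda r$ on $[s,t_0]$ and $X^d_{t_0}<b(\zeta_0)-2L\lambda r$. In that case (B) gives $\tau\le t_0$, so $(\tau,X'_\tau)\in B_{3\lambda r}(\zeta_0)$. Hence $\bP(\Gamma)\le C_\lambda Ar^{d+1}$, and
\[
\int_{|y-x_0|<\lambda r}U(s,y)\,dy\le2\lambda r\,\bP(\Gamma)\le C_\lambda Ar^{d+2}.
\]

If $\|z-z_0\|\le r$, then $r^2\le t-s\le3r^2$, and \eqref{e:sub} gives $U(t,\cdot)\le p_{t-s}*U(s,\cdot)$. Split this convolution into the ball $|y-x_0|<\lambda r$ and the dyadic annuli around it. We obtain
\[
m(r)\le C_\lambda Ar^2+C\sum_{k\ge0}e^{-4^k\lambda^2/C}\,m(2^{k+2}\lambda r),
\]
with $C$ depending only on $d$. Choose $\lambda$ so large that $C\sum_ke^{-4^k\lambda^2/C}(2^{k+2}\lambda)^2\le\frac12$.

For $\eps>0$ the quantity $\Theta_\eps=\sup_{r\ge\eps}m(r)/r^2$ is finite. The last inequality shows that
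\[
\Theta_\eps\le C_\lambda A+\frac4{t_0}\sup m+\frac12\Theta_\eps ,
\]
where the middle term accounts for the radii with $r^2>t_0/4$. So $\Theta_\eps$ is bounded independently of $\eps$, which proves \eqref{e:growth}.

\end{document}
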